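\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\ccc}{\mathfrak{c}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\QQ}{\mathfrak{Q}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\spin}{\mathrm{spin}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\title{\sffamily\bfseries Spins in quartic fields and level raising\\ for even Galois representations}
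\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Ramakrishna's conjecture of 1998 that two thirds of the eligible primes raise the level of his even Galois representation onto $\SL_2(\Z_3)$. Until now it was not known unconditionally that infinitely many do. The proof rests on an oscillation theorem for power residue spins in extensions that need not be Galois, and it uses no conjecture on short character sums.
\end{abstract}

\section{Introduction}
A basic operation in algebraic number theory is to allow ramification at one more prime. It produces new abelian extensions, new Selmer classes and new Galois representations, and the Chebotarev Density Theorem describes how these behave at places fixed in advance. It does not describe their behaviour at the added prime, because the field in which that prime has to split moves with it. In deformation theory this difficulty is usually avoided by adding two primes at a time \cite{KLR}.

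Friedlander, Iwaniec, Mazur and Rubin \cite{FIMR} showed that questions of this kind can be approached by a sieve. They studied the \emph{spin} of a prime, which is its quadratic character modulo a conjugate, and Koymans and Milovic \cite{KM} treated several spins at once in any Galois field. Both papers rely on Conjecture $C_n$. This asks for a power saving in sums of a real character of modulus $q$ over arbitrary intervals of length $q^{1/n}$, and it is known only for $n\leq 3$, by Burgess \cite{Burgess}. Recently Fischer and Uttenthal \cite{FU} showed that a cubic version of $C_{12}$ would settle a conjecture of Ramakrishna on even Galois representations. Our aim is to prove that conjecture outright.

We work in the following setting. Let $k$ be a number field containing the $m$-th roots of unity, $m\geq 2$. Let $F/k$ be an extension of degree $n\geq 2$ with normal closure $L$, and put $G=\Gal(L/k)$. The conjugates of $\alpha\in F$ over $k$ are $\alpha^{(1)}=\alpha,\alpha^{(2)},\ldots,\alpha^{(n)}$, and $G$ permutes the indices. Take integers $e_{ij}\geq 0$, for $i\neq j$, that are constant on $G$-orbits of ordered pairs, and put
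$$
\alpha^\dagger=\prod_{j\neq 1}(\alpha^{(j)})^{e_{1j}}\in F .
$$
The spin of a prime is the $m$-th power residue symbol of $\pi^\dagger$ modulo a generator $\pi$. To normalize the generator we prescribe its class $\kappa$ modulo $m$-th powers at a finite set of places $S$. The resulting function $\spin_\kappa$ is defined in Section~\ref{sDef}. Call $\{i,j\}$ an \emph{edge} if $e_{ij}+e_{ji}>0$, and let $E$ be the number of edges.

\begin{theorem}\label{tSpin}
Suppose that $E\leq n+2$, that $m\nmid e_{12}+e_{21}$, and that the $G$-orbit of $\{1,2\}$ is a connected graph on $\{1,\ldots,n\}$. Let $\psi$ be a Hecke character of $F$ of finite order, unramified outside $S$. Then there is $\eta>0$ such that, for every $\kappa$ and all $X\geq 2$,
$$
\sum_{\substack{\N\PP\leq X\\ \PP\text{ prime}}}\psi(\PP)\,\spin_\kappa(\PP)\ll X^{1-\eta}.
$$
\end{theorem}

A generator of a cyclic extension, as in \cite{FIMR}, gives a cycle and is covered. The case that matters to us is the extreme one, the complete graph on four vertices. There $F/k$ is a quartic extension with group $A_4$ or $S_4$, $m\geq3$, and $\alpha^\dagger=\N_{F/k}(\alpha)/\alpha$.

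This case describes the behaviour at the added prime for cubic characters of quartic fields. Let $K$ be a quartic field whose normal closure $\widetilde K$ satisfies
\begin{equation}\label{eA4}
\Gal(\widetilde K(\zeta_3)/\Q(\zeta_3))\cong A_4 .
\end{equation}
Such a field is attached to every mod $3$ representation of $G_\Q$ that maps $G_{\Q(\zeta_3)}$ onto $\SL_2(\FF_3)$, whether even or odd. Let $\mathcal C_K$ be the set of primes $p\equiv1\bmod 3$ with $p\OO_K=\pp\pp'$, where $\pp$ has degree $1$ and $\pp'$ has degree $3$. Fix a finite set $\Sigma$ of finite places of $K$ and a character $z:\prod_{v\in\Sigma}K_v^\times\to\mu_3$. For $p\in\mathcal C_K$ not below $\Sigma$, let $\mathcal H_p$ be the set of id\`ele class characters $h$ of $K$ of order $3$ that agree with $z$ at $\Sigma$, ramify at $\pp$, and ramify at no other place outside $\Sigma$. For the remaining $p$ let $\mathcal H_p$ be empty.

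\begin{theorem}\label{tOne}
Assume \eqref{eA4}, and let $\psi$ be a Hecke character of $K$ of finite order. Then there is $\eta>0$ such that
$$
\sum_{\substack{p\leq X\\ p\in\mathcal C_K}}\psi(\pp)\sum_{h\in\mathcal H_p}h(\pp')\ll X^{1-\eta}.
$$
\end{theorem}

We turn to the application. Ramakrishna \cite{R1} lifted an even representation $\bar\rho:G_\Q\to\SL_2(\FF_3)$ to a surjection $\rho:G_\Q\to\SL_2(\Z_3)$ ramified only at $3$ and $349$. In \cite{R2} he studied level raising for $\rho$ at the primes of
$$
\mathcal C=\{p\equiv 1\bmod 3:\ \bar\rho(\mathrm{Frob}_p)\text{ has order }3\}.
$$
A prime that raises the level, in the sense of \cite{R2,FU}, yields another surjective lift of $\bar\rho$, ramified at $p$ and unramified outside $\{3,349,p\}$. Ramakrishna predicted that two thirds of the primes in $\mathcal C$ do so, and he pointed out that even their infinitude was unknown \cite[p.\ 99]{R2}. Fischer and Uttenthal obtained the density $2/3$ under their Conjecture $C_{12}$. We remove this hypothesis.

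\begin{theorem}\label{tRam}
The primes that raise the level of $\rho$ have natural density $2/3$ in $\mathcal C$. In particular, there are infinitely many even surjective representations $G_\Q\to\SL_2(\Z_3)$, each unramified outside three primes.
\end{theorem}

Here is how the conjecture is avoided. The papers \cite{FIMR,KM,FU} cut the ring of integers into parallel lines, on each of which the spin is a Dirichlet character. In our setting a line has about $Z$ points and the modulus is about $Z^E$. Burgess's method needs a modulus below $Z^4$, while in the quartic case $E=6$. We do not try to estimate all of these sums. By averaging over many directions, we show that it is enough to treat the lines whose modulus has a divisor of size $Z^{n-3/2}$ made of small primes. That divisor is removed by differencing, and what remains is within reach of Burgess's method.

The differencing is the $q$-analogue of van der Corput's method, due to Heath-Brown \cite{HB} and Graham and Ringrose \cite{GR}; see also Chang \cite{Chang} for short sums to composite moduli. The restriction to lines, the sieve and the treatment of bilinear sums are taken from \cite{FIMR,KM}. The translation of level raising into a cubic symbol is due to Ramakrishna and to Fischer and Uttenthal.

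We do not prove Conjecture $C_n$. Nor does Theorem~\ref{tSpin} reach the general joint spins of \cite{KM}: the pair $\sigma,\sigma^2$ in a cyclic field of degree $n\geq5$ already gives $2n$ edges.

\section{Prerequisites}
Put $g=[k:\Q]$ and $d=ng=[F:\Q]$. We write $\N$ for the absolute norm. We write $|x|$ for the largest absolute value of a conjugate of $x$ over $\Q$, and extend this to a norm on $F\otimes\R$. Implied constants may depend on $k,F,m,(e_{ij}),S,\psi$ and on $\epsilon>0$ where it appears. The hypotheses of Theorem~\ref{tSpin} are in force until the end of Section~\ref{sBil}.

Three standard facts are used without comment. All successive minima of a non-zero ideal $\aaa$ in a fixed field of degree $g$ are $\asymp(\N\aaa)^{1/g}$. A non-zero integer of such a field, of size $H^{O(1)}$, has $O(H^\epsilon)$ divisors of size $H^{O(1)}$. For fixed $c>0$ it has $O(1)$ prime factors of norm exceeding $H^c$.

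\subsection{Power residue symbols and reciprocity}\label{sSym}
Let $S$ be a finite set of places of $\Q$ containing $\infty$, the primes dividing $m$ and the primes ramified in $L$. We use the same letter for the places above $S$ in any field, and we assume that $\OO_{F,S}$ is a principal ideal domain. Put $F_S=\prod_{v\in S}F_v$. The \emph{type} of $x\in F^\times$ is its class in the finite group $F_S^\times/F_S^{\times m}$.

For $x,y\in\OO_{F,S}$ with $y\neq0$, define
$$
\leg{x}{y}=\prod_{\PP\notin S,\ \PP\mid y}\leg{x}{\PP}^{v_\PP(y)},
$$
where $(x/\PP)\in\mu_m\cup\{0\}$ is the $m$-th power residue symbol. The product formula for Hilbert symbols \cite[Ch.\ VI, \S8]{Neu} gives, for non-zero $x$ and $y$,
\begin{equation}\label{eRec}
\leg{x}{y}=\varepsilon(x,y)\leg{y}{x}.
\end{equation}
Here $\varepsilon(x,y)\in\mu_m$ is a product of Hilbert symbols at $S$. It is bimultiplicative and depends only on the types of $x$ and $y$. In particular $(u/y)=\varepsilon(u,y)$ for an $S$-unit $u$.

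Let $\qq\notin S$ be a prime of $k$, and fix a prime $\QQ$ of $L$ above it. The primes of $F$ above $\qq$ are
\begin{equation}\label{ePrimes}
\PP_i=\{x\in\OO_F:\ x^{(i)}\in\QQ\},\qquad\text{and}\qquad v_{\PP_i}(x)=v_\QQ(x^{(i)}).
\end{equation}
They correspond to the orbits of the Frobenius of $\QQ$ on the indices, and the residue degree over $\qq$ is the length of the orbit. The symbol $(x/\PP_i)$ equals the symbol at $\qq$ of the norm of $x$ between the residue fields.

\subsection{Definition of spin}\label{sDef}
For non-zero $\alpha\in\OO_{F,S}$ put
$$
s(\alpha)=\leg{\alpha^\dagger}{\alpha}.
$$
The map $\alpha\mapsto\alpha^\dagger$ is a product of powers of norms from the factors of $F\otimes_kF$. It therefore extends to an endomorphism of $F_S^\times$, and the type of $\alpha$ determines that of $\alpha^\dagger$. For an $S$-unit $u$ we have
\begin{equation}\label{eUnit}
s(u\alpha)=\varepsilon(u^\dagger,\alpha)\,s(\alpha).
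\end{equation}
Let $\kappa$ be a type. If $\aaa\subset\OO_F$ is an ideal prime to $S$ and $\aaa\OO_{F,S}$ has a generator $\alpha$ of type $\kappa$, put $\spin_\kappa(\aaa)=s(\alpha)$. By \eqref{eUnit} this does not depend on $\alpha$. For all other ideals put $\spin_\kappa(\aaa)=0$. We abbreviate $a_\aaa=\psi(\aaa)\spin_\kappa(\aaa)$.

\subsection{Class group representatives and fundamental domains}\label{sRed}
Choose integral ideals supported on $S$, one in each ideal class. Choose also a cone $\mathcal D\subset F\otimes\R$ which is a fundamental domain for $\OO_F^\times$, such that $\{x\in\mathcal D:|\N x|\leq1\}$ is bounded and has Lipschitz boundary \cite[Ch.\ VI, \S3]{Lang}. For every ideal $\aaa$ prime to $S$ there is a unique $\alpha\in\mathcal D$ with $(\alpha)=\aaa\ccc$ for one of the chosen ideals $\ccc$. We call $\alpha$ the \emph{reduced generator} of $\aaa$. It satisfies $|\alpha|\ll(\N\aaa)^{1/d}$.

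Reduced generators have bounded valuations at $S$. Hence there is a fixed integer $M_0$ with the following property. The class of $\alpha\in\mathcal D\cap\OO_F$ modulo $M_0$ and its signs at the real places determine whether $\alpha$ is a reduced generator, and if it is, they determine $\ccc$, $\psi(\aaa)$ and the type of $\alpha$.

Let $\alpha$ and $\beta$ be the reduced generators of $\aaa$ and $\bb$. We have $s(\alpha\beta)=s(\alpha)s(\beta)(\alpha^\dagger/\beta)(\beta^\dagger/\alpha)$. So \eqref{eRec} and \eqref{eUnit} give
\begin{equation}\label{eFact}
\spin_\kappa(\aaa\bb)=c(\alpha,\beta)\,s(\alpha)s(\beta)\,\Phi(\alpha,\beta),\qquad
\Phi(\alpha,\beta)=\leg{\alpha^\dagger}{\beta}\leg{\alpha}{\beta^\dagger},
\end{equation}
where $c(\alpha,\beta)\in\mu_m\cup\{0\}$ depends only on the types of $\alpha$ and $\beta$. As a function of $\alpha\in\OO_F$, the kernel $\Phi(\alpha,\beta)$ is completely multiplicative and periodic modulo $\N\bb$.

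\subsection{Short character sums}
The next lemma takes the place of Conjecture $C_n$.

\begin{lemma}\label{lHybrid}
Fix $l\geq1$. There is $\eta_1>0$, depending only on $g$ and $l$, with the following property. Let $H\geq2$ and $Z=H^g$. Let $\rr\neq(1)$ be a squarefree ideal of $\OO_k$ with $\N\rr\leq Z^{15/4}$, all of whose prime factors have norm greater than $Z^{1/100}$. Let $\chi$ be a primitive character of $(\OO_k/\rr)^\times$, extended by zero. For $1\leq i\leq l$ let $\phi_i$ be a function on $\OO_k$, bounded by $1$ and periodic modulo an ideal $\aaa_i$ prime to $\rr$ with $\N\aaa_i\leq Z^{1/40}$. Then for every $b\in\OO_k$ and every convex set $\mathcal B\subset\{t\in k\otimes\R:|t|\leq2H\}$,
$$
\sum_{t\in\mathcal B\cap\OO_k}\chi(t+b)\phi_1(t)\cdots\phi_l(t)\ll_l ZH^{-\eta_1}.
$$
\end{lemma}

\begin{proof}
We may assume that $H$ is large. The ideal $\rr$ has $O(1)$ prime factors, and each lies above a rational prime greater than $H^{1/100}$. Choose non-zero $\xi_i\in\aaa_i$ with $|\xi_i|\ll(\N\aaa_i)^{1/g}\leq H^{1/40}$. The ideal $(\xi_i)\aaa_i^{-1}$ has bounded norm, so $\xi_i$ is prime to $\rr$. Put $W=\lfloor H^{1/200}\rfloor$ and $A=Z^{15/16}$. Let $\mathcal A$ be the set of $a\in\OO_k$ prime to $\rr$ with $|a|\leq H^{15/16}$, so that $\#\mathcal A\asymp A$.

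Replace $t$ by $t+a(\xi_1h_1+\cdots+\xi_lh_l)$, and average over $a\in\mathcal A$ and $h_1,\ldots,h_l\in\{1,\ldots,W\}$. The shift has size $O(H^{0.97})$. Since $\mathcal B$ is convex, the sum changes by $O(ZH^{-0.03})$. After the shift, the factor $\phi_i$ does not depend on $h_i$. We remove these factors by applying the Cauchy--Schwarz inequality once for each $i$. For fixed $t$ and $a$, this bounds the average over the $h_i$ by $V(y)^{1/2^l}$, where $y=(t+b)a^{-1}\bmod\rr$ and
$$
V(y)=\mathop{\mathbb E}_{h_i^0,\,h_i^1}\ \prod_{\omega\in\{0,1\}^l}\chi_\omega\Big(y+\sum_i\xi_ih_i^{\omega_i}\Big)\geq0 .
$$
Here $\mathbb E$ denotes an average, and $\chi_\omega$ is $\chi$ or $\bar\chi$ according as $\sum\omega_i$ is even or odd.

Let $\nu$ be the probability distribution of $y$ when $t$ is uniform in $\{t\in\OO_k:|t|\leq2H\}$ and $a$ is uniform in $\mathcal A$. Put $u=800g$. By H\"older's inequality, our sum is
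\begin{equation}\label{eHolder}
\ll ZH^{-0.03}+Z\Big(\sum_{y\bmod\rr}\nu(y)^2\sum_{y\bmod\rr}V(y)^{2u}\Big)^{1/(2^{l+1}u)} .
\end{equation}

To bound $\sum\nu(y)^2$ we count the solutions of $(t+b)a'\equiv(t'+b)a\bmod\rr$. For fixed $a,a'$, the difference of two solutions is a solution of $xa'\equiv x'a\bmod\rr$ with $|x|,|x'|\leq4H$. So it is enough to count solutions of this homogeneous congruence. There are $O(1+ZA/\N\rr)$ possibilities for $xa'-x'a\in\rr$ and $O(ZA)$ for $(x',a)$. If $x\neq0$, these leave $O(Z^\epsilon)$ possibilities for $(x,a')$. If $x=0$, then $x'\in\rr$, which gives $O(A^2(1+Z/\N\rr))$ solutions. Hence
\begin{equation}\label{eEnergy}
\sum_y\nu(y)^2\ll Z^\epsilon\big((ZA)^{-1}+(\N\rr)^{-1}\big).
\end{equation}

Next expand $V(y)^{2u}$ as an average over $2u$ independent cubes, with vertices $x_{j,\omega}=\sum_i\xi_ih_{j,i}^{\omega_i}$ for $1\leq j\leq2u$. The sum over $y$ factors over the primes $\qq\mid\rr$. Suppose that for some $j$ the vertex $x_{j,0}$ is incongruent modulo $\qq$ to every other vertex. Then the factor at $\qq$ is $O((\N\qq)^{1/2})$ by Weil's bound \cite[Theorem 11.23]{IK}.

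If there is no such $j$, then for each $j$ we have $x_{j,0}\equiv x_{j',\omega'}\bmod\qq$ for some $(j',\omega')\neq(j,0)$. There are $O(1)$ such patterns; fix one. After reversing the order of the cubes if necessary, at least $u$ indices $j$ have $j'\leq j$. Choose the cubes one after another. For each such $j$, the congruence involves only cubes already chosen and the $j$-th one, and it contains a variable $h^0_{j,i}$ whose coefficient $\xi_i$ is a unit modulo $\qq$. It therefore holds with conditional probability at most $1/W$. So this exceptional case occurs, for some $\qq$, with probability $O(W^{-u})=O(Z^{-4})$. It follows that $\sum_yV(y)^{2u}\ll(\N\rr)^{1/2}$.

With \eqref{eEnergy}, the bracket in \eqref{eHolder} is $\ll Z^\epsilon(Z^{15/8-31/16}+Z^{-1/200})$. This proves the lemma.
\end{proof}

\subsection{The sieve}
We will prove that for some $\vartheta>0$, uniformly in the non-zero ideal $\bb$,
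\begin{equation}\label{eTypeI}
\sum_{\N\aaa\leq X,\ \bb\mid\aaa}a_\aaa\ll X^{1-\vartheta}.
\end{equation}
We will also prove that for $\theta=1/(6d)$ and all sequences $v_\aaa,w_\bb$ bounded by $1$,
\begin{equation}\label{eTypeII}
\sum_{\N\aaa\leq x}\ \sum_{\N\bb\leq y}v_\aaa w_\bb a_{\aaa\bb}\ll(x^{-\theta}+y^{-\theta})(xy)^{1+\epsilon}.
\end{equation}
By \cite[Proposition 5.2]{FIMR}, whose proof is a combinatorial decomposition valid in any number field, these two estimates imply
$$
\sum_{\N\aaa\leq X}a_\aaa\Lambda(\aaa)\ll X^{1-\frac{\vartheta\theta}{2+\theta}+\epsilon}.
$$
Theorem~\ref{tSpin} then follows by partial summation. Section~\ref{sLin} proves \eqref{eTypeI}, and Section~\ref{sBil} proves \eqref{eTypeII}.

\section{Linear sums}\label{sLin}
The main step is the following estimate.

\begin{proposition}\label{pCore}
There is $\eta_0>0$ with the following property. Let $H\geq2$, let $M\leq H^{\eta_0}$ be a positive integer, let $\alpha_0\in\OO_F$, and let $\mathcal R\subset\{x\in F\otimes\R:|x|\leq H\}$ be convex. Suppose that the $\alpha\in\mathcal R\cap\OO_F$ with $\alpha\equiv\alpha_0\bmod M$ are non-zero and all have the same type. Then
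$$
\sum_{\alpha\in\mathcal R\cap\OO_F,\ \alpha\equiv\alpha_0\bmod M}s(\alpha)\ll H^{d-\eta_0}.
$$
\end{proposition}

We first deduce \eqref{eTypeI}. We may assume that $\bb$ is prime to $S$; let $\beta$ be its reduced generator. Take $H\asymp X^{1/d}$ so large that all ideals of norm at most $X$ have reduced generators of size at most $H$. Put $\eta'=\eta_0/(4d)$ and $M=M_0\N\bb$. If $M>H^{\eta'}$, the trivial bound $O(X/\N\bb)$ suffices.

Otherwise write the ideals in the sum as $\aaa\bb$, and let $\alpha$ be the reduced generator of $\aaa$. By Section~\ref{sRed}, $a_{\aaa\bb}$ is $s(\alpha)$ times a bounded factor which depends only on $\bb$, the class of $\alpha$ modulo $M$, and the signs of $\alpha$. For each representative $\ccc$, the element $\alpha$ runs over residue classes modulo $M$ in a dilate, by a factor $O(H)$, of a fixed bounded region with Lipschitz boundary. Tile $F\otimes\R$ by cubes of side $H^{1-\eta'}$. The cubes that meet the boundary, or on which a real embedding changes sign, contribute $O(H^{d-\eta'})$. Proposition~\ref{pCore} applies to each of the $O(H^{d\eta'})$ remaining cubes and each of the $M^d$ residue classes. The total is $\ll H^{d-\eta'}+H^{2d\eta'+d-\eta_0}\ll H^{d-\eta'}$, which proves \eqref{eTypeI}.

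The rest of this section proves Proposition~\ref{pCore}. Let $\varrho>0$ be a small constant, let $H$ be large, and put
$$
Z=H^g,\qquad Y=Z^{1/100},\qquad r=100n-150,\qquad J=\lfloor H^\varrho\rfloor,\qquad\Omega=J^d .
$$
Thus $Y^r=Z^{n-3/2}$. All exponents written $O(1)$ below are independent of $\varrho$. We may therefore assume that each quantity $\Omega^{O(1)}$ that occurs is smaller than any given fixed power of $H$.

\subsection{Directions and weights}
We claim that there is a set $\Delta\subset\OO_F$ of $J$ elements with three properties.
\begin{itemize}
\item Each $\delta\in\Delta$ generates a prime ideal.
\item All conjugates of each $\delta\in\Delta$ have absolute value $\asymp\Omega$ and at most $\Omega$.
\item Any $d$ elements of $\Delta$ are linearly independent over $\Q$.
\end{itemize}
Indeed, the prime ideal theorem for the principal class gives $\gg\Omega^d/\log\Omega$ elements with the first two properties. Choose among them successively. At each step we must avoid $O(J^{d-1})$ proper subspaces, and these contain $O(J^{d-1}\Omega^{d-1})=O(\Omega^d/J)$ of the candidates.

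Fix $\delta\in\Delta$. A \emph{line} is a coset $\alpha+\OO_k\delta$ in $\OO_F$. The quantities
$$
\gamma_{ij}(\alpha)=\delta^{(i)}\alpha^{(j)}-\delta^{(j)}\alpha^{(i)}\in\OO_L
$$
are constant on lines, and $G$ permutes them as it permutes the pairs $(i,j)$. If $\gamma_{12}(\alpha)=0$, then the conjugates of $\alpha/\delta$ agree across every edge in the orbit of $\{1,2\}$. This orbit is connected, so
\begin{equation}\label{eKer}
\gamma_{12}(\alpha)=0\iff\alpha\in k\delta .
\end{equation}

For each prime $\qq$ of $k$ that splits completely in $L$ and has $Y<\N\qq\leq2Y$, choose one prime of $L$ above it. Let $\mathcal P$ be the set of these primes, and let $\mathcal M$ be the set of products of $r$ distinct members of $\mathcal P$. By the Chebotarev Density Theorem, $\#\mathcal M\gg Y^r(\log H)^{-r}$. For $\mm\in\mathcal M$ put
$$
\Lambda_\mm=\{\alpha\in\OO_F:\ \gamma_{12}(\alpha)\in\mm\}.
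$$
For $\QQ\in\mathcal P$ above $\qq$, the map $\alpha\mapsto(\alpha^{(i)})_i$ identifies $\OO_F/\qq^j$ with $(\OO_L/\QQ^j)^n$. The $\delta^{(i)}$ are units at $\QQ$, because $|\N\delta|<Y$. Hence $\Lambda_\mm$ has index $\N\mm\asymp Z^{n-3/2}$ in $\OO_F$.

Put $\epsilon_0=1/(4nd)$ and $R=H^{\frac{n-3/2}{n-1}-\epsilon_0}$. Call $\mm$ \emph{regular} if every $\alpha\in\Lambda_\mm$ with $|\alpha|\leq R$ lies in $k\delta$.

\begin{lemma}\label{lReg}
At least half of the $\mm\in\mathcal M$ are regular. If $\mm$ is regular, then $\Lambda_\mm$ has a basis of elements of size $O(H^{1-1/(4n)})$.
\end{lemma}

\begin{proof}
A line that meets the ball of radius $R$ has $\gg(R/\Omega)^g$ points in the ball of radius $2R$. So $\gamma_{12}$ takes $O(R^{d-g}\Omega^g)$ values on the former ball. Each non-zero value is divisible by $O(1)$ members of $\mathcal M$. By \eqref{eKer}, the number of irregular $\mm$ is $\ll R^{d-g}\Omega^g\ll Y^rH^{-\epsilon_0}\Omega^g$. This proves the first claim.

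Let $\lambda_1\leq\cdots\leq\lambda_d$ be the successive minima of $\Lambda_\mm$. Then $\lambda_1\geq1$. If $\mm$ is regular, then $\lambda_{g+1}\geq R$, since $k\delta$ has dimension $g$. Minkowski's second theorem gives
$$
\lambda_d\ll\N\mm\cdot R^{-(d-g-1)}\ll RH^{\epsilon_0(d-g)}\leq H^{1-1/(4n)}. \qedhere
$$
\end{proof}

Let $\mathcal M_\delta$ be the set of regular $\mm$. Define $w_\delta(\alpha)=0$ for $\alpha\in k\delta$, and for all other $\alpha\in\OO_F$ put
$$
w_\delta(\alpha)=\frac1{\#\mathcal M_\delta}\sum_{\mm\in\mathcal M_\delta,\ \alpha\in\Lambda_\mm}\N\mm .
$$
This weight is constant on lines. The sum has $O(1)$ terms when $|\alpha|\leq2H$, so for such $\alpha$
\begin{equation}\label{eWeight}
0\leq w_\delta(\alpha)\ll(\log H)^r .
\end{equation}
A single $w_\delta$ is far from constant. The next lemma shows that its average over the directions can be inserted into any sum.

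\begin{lemma}\label{lSample}
Let $f$ be a function on $\OO_F$, bounded by $1$ and supported on $|\alpha|\leq H$. Then
$$
\sum_\alpha f(\alpha)=\frac1J\sum_{\delta\in\Delta}\sum_\alpha f(\alpha)w_\delta(\alpha)+O\big(H^dJ^{-1/2}(\log H)^r\big).
$$
\end{lemma}

\begin{proof}
Identify $\OO_F$ with $\Z^d$, and write $\hat f(\tau)=\sum f(\alpha)e(\tau\cdot\alpha)$ for $\tau\in(\R/\Z)^d$, where $e(x)=e^{2\pi ix}$. Let $B$ be the ball $|x|\leq2H$. Let $u_\delta$ equal $w_\delta-1$ on $B$ and $0$ outside, and put $T=\lfloor H/\Omega\rfloor$. For $|\alpha|\leq H$ we have $w_\delta(\alpha)-1=T^{-1}\sum_{t=1}^Tu_\delta(\alpha+t\delta)$. Therefore
\begin{equation}\label{eFourier}
\frac1J\sum_\delta\sum_\alpha f(\alpha)(w_\delta(\alpha)-1)=\int\hat f(\tau)\,\frac1J\sum_\delta\hat u_\delta(-\tau)D_\delta(\tau)\,d\tau,
\end{equation}
where $D_\delta(\tau)=T^{-1}\sum_{t=1}^Te(t\tau\cdot\delta)$.

Call $\tau$ \emph{major} if $\|\tau\cdot\delta\|\leq J/T$ for at least $d$ of the $\delta\in\Delta$. If $\tau$ is not major, then $J^{-1}\sum_\delta|D_\delta(\tau)|^2\leq d/J+J^{-2}$. By the Cauchy--Schwarz inequality, Parseval's identity and \eqref{eWeight}, such $\tau$ contribute $O(H^dJ^{-1/2}(\log H)^r)$ to \eqref{eFourier}.

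Let $\tau$ be major. Any $d$ directions are independent, so Cramer's rule gives
$$
\tau=a/q+\tau_0,\qquad a\in\Z^d,\qquad1\leq q\ll\Omega^d,\qquad|\tau_0|\ll\Omega^{O(1)}/H .
$$
In particular the major $\tau$ have measure $O(\Omega^{O(1)}H^{-d})$. We claim that
\begin{equation}\label{eMajor}
\hat u_\delta(\tau)\ll\Omega^{O(1)}H^{d-1/(4n)}
\end{equation}
for every $\delta\in\Delta$. As $u_\delta$ is real and $|\hat f|\ll H^d$, this makes the contribution of the major $\tau$ negligible and completes the proof.

Let $\mm$ be regular. The rational primes dividing $\N\mm$ exceed $H^{1/100}>q$, so $\OO_F=\Lambda_\mm+q\OO_F$. Each coset of $\Lambda_\mm$ therefore has a representative $x\in q\OO_F$. Reducing modulo $q\Lambda_\mm$, we may assume that $|x|\ll R_1:=qH^{1-1/(4n)}$. Then $e(\tau\cdot x)=1+O(|\tau_0|R_1)$. By Lemma~\ref{lReg}, the lattice $\Lambda_\mm$ has $O(H^d/\N\mm)$ points in $B$, and $O(R_1H^{d-1}/\N\mm)$ points within $O(R_1)$ of the boundary of $B$. Hence
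$$
\sum_{\alpha\in(x+\Lambda_\mm)\cap B}e(\tau\cdot\alpha)=\sum_{\alpha\in\Lambda_\mm\cap B}e(\tau\cdot\alpha)+O\left(\frac{(|\tau_0|+H^{-1})R_1H^d}{\N\mm}\right).
$$
Sum over the $\N\mm$ cosets and average over $\mm$. This gives \eqref{eMajor}, except for the change we made to $w_\delta$ on $k\delta$. That subspace has $O(Z)$ integral points in $B$, so the change contributes $O(Z\cdot Z^{n-3/2})=O(H^{d-1/2})$.
\end{proof}

\subsection{Sums along lines}
Fix $\delta\in\Delta$ again. Call $\alpha\in\OO_F$ \emph{typical} if the following conditions hold. Each depends only on the line of $\alpha$.
\begin{itemize}
\item[(a)] $\delta\nmid\alpha$, and $\gamma_{ij}(\alpha)\neq0$ for all $i\neq j$.
\item[(b)] No prime of $L$ above a prime of $k$ of norm greater than $Y$ divides $\gamma_{ij}(\alpha)$ for two different pairs $\{i,j\}$.
\item[(c)] $\QQ^2\nmid\gamma_{12}(\alpha)$ for every $\QQ\in\mathcal P$.
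\end{itemize}

\begin{lemma}\label{lTyp}
All but $O(H^d/J)$ of the $\alpha\in\OO_F$ with $|\alpha|\leq H$ are typical.
\end{lemma}

\begin{proof}
Condition (a) excludes $O(H^d\Omega^{-d}+H^{d-1})$ points. For $\QQ\in\mathcal P$ above $\qq$, the $\alpha$ with $\QQ^2\mid\gamma_{12}(\alpha)$ form a lattice of index $(\N\qq)^2$ containing $\qq^2\OO_F$. So (c) excludes $O(H^d/Y)$ points.

For (b) we use the elimination argument of the geometric sieve \cite{Bhargava}, which also appears in \cite{KM}. Let $\ell$ and $\ell'$ be the forms $\gamma_{ij}$ for two different pairs. They are linear forms in the coordinates $x_1,\ldots,x_d$ of $\alpha$, with coefficients in $\OO_L$ of size $O(\Omega)$. They are not proportional, by the independence of field embeddings. Say $x_1$ has coefficient $c\neq0$ in $\ell$ and coefficient $c'$ in $\ell'$. Then $\ell''=c\ell'-c'\ell$ is a non-zero form that does not involve $x_1$, and it vanishes at $O(H^{d-1})$ of our points.

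Fix $x_2,\ldots,x_d$ with $\ell''\neq0$. A prime $\QQ$ as in (b) dividing $\ell$ and $\ell'$ divides $\ell''$, so there are $O(1)$ possibilities for $\QQ$. None of them divides $c$, since $|\N c|<Y$. The condition $\QQ\mid\ell$ therefore confines $x_1$ to one class modulo a rational prime greater than $H^{1/100}$. Thus (b) excludes $O(H^{d-1/100})$ points.
\end{proof}

Let $f(\alpha)$ equal $s(\alpha)$ for the $\alpha$ summed over in Proposition~\ref{pCore}, and $0$ otherwise.

\begin{lemma}\label{lLine}
There is $\eta_2>0$, independent of $\varrho$, with the following property. Suppose that $M\leq H^{1/100}$, that $|\alpha|\leq H$, that $\alpha$ is typical, and that $w_\delta(\alpha)\neq0$. Then
$$
\sum_{t\in\OO_k}f(\alpha+t\delta)\ll ZH^{-\eta_2}.
$$
\end{lemma}

\begin{proof}
Write $\gamma_{ij}=\gamma_{ij}(\alpha)$, and put $\Gamma=\prod_{j\neq1}\gamma_{1j}^{e_{1j}}$. This is a non-zero element of $\OO_F$. Let $\alpha'=\alpha+t\delta$. Since $\gamma_{1j}\equiv\delta\alpha'^{(j)}\bmod\alpha'$, we have $\Gamma\equiv\delta^{e}\alpha'^\dagger\bmod\alpha'$ with $e=\sum_je_{1j}$. The prime $\delta$ does not divide $\alpha'$, so
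$$
s(\alpha')=\leg{\delta}{\alpha'}^{-e}\leg{\Gamma}{\alpha'}.
$$
On the support of $f$ the type of $\alpha'$ is constant, and $(\alpha'/\delta)=(\alpha/\delta)$. By \eqref{eRec}, on this support,
$$
s(\alpha+t\delta)=c\leg{\alpha+t\delta}{\Gamma}=c\prod_\qq\phi_\qq(t),\qquad
\phi_\qq(t)=\prod_{\PP\mid\qq,\ \PP\mid\Gamma}\leg{\alpha+t\delta}{\PP}^{v_\PP(\Gamma)} .
$$
Here $c$ is a root of unity independent of $t$, and $\qq$ runs over the primes of $k$ outside $S$ dividing $\N_{F/k}\Gamma=\prod_{i\neq j}\gamma_{ij}^{e_{ij}}$. Each $\phi_\qq$ is bounded by $1$ and periodic modulo $\qq$.

\emph{The size of the modulus.} The product of the $\gamma_{ij}$ over the $E$ edges $\{i,j\}$ generates a $G$-stable ideal. Each of our primes $\qq$ is unramified in $L$ and has a prime factor dividing this ideal, so $\qq\OO_L$ divides it. Taking norms, we get
\begin{equation}\label{eSize}
\prod_\qq\N\qq\leq(2H\Omega)^{Eg}\ll Z^{n+2}\Omega^{O(1)}.
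\end{equation}
Since $w_\delta(\alpha)\neq0$, at least $r$ of the $\qq$ lie below a member of $\mathcal P$ dividing $\gamma_{12}$. They have norms in $(Y,2Y]$. Let $\qq_0$ be one of them.

\emph{The large primes.} Suppose that $\N\qq>Y$, and fix $\QQ\mid\qq$. By (b), there is exactly one pair $\{i,j\}$ with $v:=v_\QQ(\gamma_{ij})>0$. The Frobenius of $\QQ$ preserves this pair. So the common residue of $(\alpha/\delta)^{(i)}$ and $(\alpha/\delta)^{(j)}$ modulo $\QQ$ is an element $b_\qq$ of $\OO_k/\qq$. By \eqref{ePrimes},
$$
v_{\PP_h}(\Gamma)=\sum_{h'\neq h}e_{hh'}v_\QQ(\gamma_{hh'})\qquad(1\leq h\leq n).
$$
Thus only $\PP_i$ and $\PP_j$ can divide $\Gamma$, and their exponents are $e_{ij}v$ and $e_{ji}v$. Modulo these primes we have $\alpha+t\delta\equiv\delta(t+b_\qq)$. Either they are distinct and of degree $1$ over $\qq$, or they coincide, have degree $2$, and $e_{ij}=e_{ji}$. In both cases there is a root of unity $c_\qq$ with
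\begin{equation}\label{eLocal}
\phi_\qq(t)=c_\qq\leg{t+b_\qq}{\qq}^{(e_{ij}+e_{ji})v}.
\end{equation}
For $\qq_0$ the exponent is $e_{12}+e_{21}$, by (c), and this is not divisible by $m$.

Let $\rr$ be the product of $\qq_0$ and those $\qq$ with $\N\qq>2Y$ for which the exponent in \eqref{eLocal} is not divisible by $m$. Then $\prod_{\qq\mid\rr}\phi_\qq(t)$ is a constant times $\chi(t+b)$, for a primitive character $\chi$ modulo $\rr$ and some $b\in\OO_k$. Dividing \eqref{eSize} by the norms of the $r$ primes above, we find
$$
\N\rr\ll Y^{1-r}Z^{n+2}\Omega^{O(1)}=Z^{7/2+1/100}\Omega^{O(1)} .
$$
Hence $\N\rr\leq Z^{15/4}$.

The condition $\alpha+t\delta\in\mathcal R$ restricts $t$ to a convex subset of $|t|\leq2H$. There are $O(1)$ further primes with $\N\qq>2Y$. For each of them $\phi_\qq$ is constant outside one residue class, so it can be replaced by a constant at a cost of $O(Z/Y)$.

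\emph{The small primes.} The remaining $\qq$ have norm at most $2Y$. Group them into ideals of norm at most $4Y^2\leq Z^{1/40}$, all but one of norm greater than $2Y$. By \eqref{eSize} there are at most $100(n+3)+1$ groups. The product of the $\phi_\qq$ in a group is periodic modulo the corresponding ideal, which is prime to $\rr$. Finally, the indicator of $\alpha+t\delta\equiv\alpha_0\bmod M$ is periodic modulo $M\OO_k$. This ideal has norm at most $Y$, so it too is prime to $\rr$. Lemma~\ref{lHybrid} with $l=100(n+3)+2$ now completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pCore}]
Apply Lemma~\ref{lSample} to $f$. For each $\delta$, the atypical $\alpha$ contribute $O(H^dJ^{-1}(\log H)^r)$ to $\sum fw_\delta$, by Lemma~\ref{lTyp} and \eqref{eWeight}. There are $O(H^d\Omega^g/Z)$ lines meeting the ball $|x|\leq H$, and Lemma~\ref{lLine} applies to every typical one with $w_\delta\neq0$. Therefore
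$$
\sum_\alpha f(\alpha)\ll H^d(\log H)^r\big(J^{-1/2}+\Omega^gH^{-\eta_2}\big).
$$
Fix $\varrho$ small enough in terms of $\eta_2$ and the exponents $O(1)$ above. The proposition follows with $\eta_0=\varrho/3$.
\end{proof}

\section{Bilinear sums}\label{sBil}
We prove \eqref{eTypeII} by the method of \cite{FIMR,KM}. By symmetry we may assume that $y\leq x$. Split the sum according to the types of the reduced generators, apply \eqref{eFact}, and absorb $\psi$, $s(\alpha)$ and $s(\beta)$ into the coefficients. It remains to bound
$$
\mathcal S=\sum_\alpha\sum_\beta v_\alpha w_\beta\Phi(\alpha,\beta),
$$
where $\alpha$ and $\beta$ run over the reduced generators of ideals of norm at most $x$ and $y$, and $|v_\alpha|,|w_\beta|\leq1$.

\begin{lemma}\label{lOrth}
Let $\beta,\beta'$ be the reduced generators of $\bb,\bb'$. If $q=\N\bb\,\N\bb'$ is not squarefull, then
$$
\sum_{\alpha\bmod q}\Phi(\alpha,\beta)\overline{\Phi(\alpha,\beta')}=0 .
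$$
\end{lemma}

\begin{proof}
Let $p$ divide $q$ exactly once. Then exactly one prime $\PP$ above $p$ divides $\bb\bb'$. It has degree one and occurs to the first power, say in $\bb$. Let $\pi$ generate $\PP\OO_{F,S}$. By the Chinese Remainder Theorem, it suffices to find a unit $\alpha$ modulo $p$ with
$$
\leg{\alpha^\dagger}{\PP}\leg{\alpha}{\pi^\dagger}\neq1 .
$$

Choose $\QQ$ above $\PP$ and use the notation \eqref{ePrimes}. Then $\PP=\PP_1$ and Frobenius fixes the index $1$, so $\PP_2\neq\PP_1$. Take $\alpha$ to be a unit at $\PP_2$ and congruent to $1$ at the other primes above $p$. Modulo $\QQ$, the element $\alpha^\dagger$ is the $e_{12}$-th power of the product of the $\alpha^{(j)}$ over the Frobenius orbit of $2$. That product is the residue field norm of $\alpha\bmod\PP_2$. Hence $(\alpha^\dagger/\PP)=(\alpha/\PP_2)^{e_{12}}$.

On the other hand,
$$
v_{\PP_2}(\pi^\dagger)=\sum_{j\neq2}e_{2j}v_\QQ(\pi^{(j)})=e_{21}.
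$$
The expression in question is therefore $(\alpha/\PP_2)^{e_{12}+e_{21}}$. Since $m\nmid e_{12}+e_{21}$, it is not identically $1$.
\end{proof}

Put $l=3d$. H\"older's inequality and the multiplicativity of $\Phi$ give
$$
|\mathcal S|^l\ll y^{l-1}\sum_\beta\Big|\sum_\alpha v_\alpha\Phi(\alpha,\beta)\Big|^l=y^{l-1}\sum_{|\alpha|\ll x^3}v'_\alpha\sum_\beta w'_\beta\Phi(\alpha,\beta).
$$
Here $\alpha$ now runs over all integers of $F$ in a ball of radius $O(x^3)$. We have $|w'_\beta|\leq1$, and $v'_\alpha\ll x^\epsilon$ by the divisor bound. By the Cauchy--Schwarz inequality,
$$
|\mathcal S|^{2l}\ll y^{2l-2}x^{l+\epsilon}\sum_{\beta,\beta'}\Big|\sum_{|\alpha|\ll x^3}\Phi(\alpha,\beta)\overline{\Phi(\alpha,\beta')}\Big| .
$$
There are $O(y^{1+\epsilon})$ pairs for which $q\leq y^2$ is squarefull, and for them the inner sum is $O(x^l)$. For the other pairs, split the ball into cubes of side $q$. Lemma~\ref{lOrth} shows that the inner sum is $O(qx^{3(d-1)})=O(x^l/y)$. Thus $|\mathcal S|^{2l}\ll(xy)^{2l+\epsilon}y^{-1}$. This proves \eqref{eTypeII}, and with it Theorem~\ref{tSpin}.

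\section{Level raising}
\begin{proof}[Proof of Theorem~\ref{tOne}]
Take $k=\Q(\zeta_3)$, $F=K(\zeta_3)$, $L=\widetilde K(\zeta_3)$, $m=3$, and $e_{ij}=1$ for all $i\neq j$. By \eqref{eA4} we have $n=4$ and $G=A_4$, and the six edges form a single orbit. So Theorem~\ref{tSpin} applies, with $\alpha^\dagger=\N_{F/k}(\alpha)/\alpha$. A bar over an element will denote the non-trivial automorphism of $F/K$, which inverts $\zeta_3$.

Choose $S$ as in Section~\ref{sSym}, so large that it contains $\Sigma$ and the ramified places of $\psi$, and that $\OO_{K,S}$ is also a principal ideal domain. We may discard the primes $p\in S$. Splitting $\mathcal H_p$ according to the components of $h$ at $S$, we may then assume that $z$ is a character of $K_S^\times$ and prescribes all of these components.

The primes $\PP$ of $F$ above the primes $\pp$, for $p\in\mathcal C_K$, are exactly the primes of absolute degree one that are inert in the cyclic cubic extension $L/F$. Two of them lie above each $\pp$, and the symbols $(\cdot/\PP)$ are the two cubic characters of $(\OO_K/\pp)^\times$. So each pair $(p,h)$ determines a prime $\PP$, by the rule that $h$ agrees with $(\cdot/\PP)$ on the local units at $\pp$. Conversely, fix $\PP$. Since $\OO_{K,S}$ is principal, there is at most one such $h$, and there is one precisely when
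\begin{equation}\label{eExist}
z(u)\leg{u}{\PP}=1\qquad\text{for all }u\in\OO_{K,S}^\times .
\end{equation}

Fix representatives $\kappa$ for the types modulo the types of the $S$-units of $F$. Then $\PP$ has a generator $\alpha$ whose type $\kappa$ is one of the representatives, and this $\kappa$ is unique. By \eqref{eRec}, the validity of \eqref{eExist} depends only on $\kappa$.

Assume that \eqref{eExist} holds. The element $\pi=\alpha\bar\alpha$ generates $\pp\OO_{K,S}$, and $\pi'=\N_{K/\Q}(\pi)/\pi$ generates $\pp'\OO_{K,S}$. The character $h$ is trivial on the principal id\`ele $\pi'$, so
\begin{equation}\label{eProd}
h(\pp')\,z(\pi')\leg{\pi'}{\PP}=1 .
\end{equation}
The value $z(\pi')$ depends only on $\kappa$. Put $a=\N_{F/k}\alpha$. Then $\pi'=\alpha^\dagger\bar a/\bar\alpha$. As $\PP$ has degree one and $p$ splits in $k$, we obtain
\begin{equation}\label{eSplit}
\leg{\pi'}{\PP}=s(\alpha)\leg{\bar a}{a}_k\leg{\bar\alpha}{\alpha}_F^{-1},
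\end{equation}
where the subscript gives the field in which the symbol is taken, and the last two symbols are non-zero.

These two symbols also depend only on $\kappa$. Indeed, let $x$ be $a$ or $\alpha$. Applying the bar gives $(x/\bar x)=(\bar x/x)^{-1}$. The reciprocity law in $k$ or $F$ then gives $(\bar x/x)^2=\varepsilon(\bar x,x)$. The right side depends only on $\kappa$, and squaring is a bijection on $\mu_3$.

By \eqref{eProd} and \eqref{eSplit}, $h(\pp')=c_\kappa\overline{\spin_\kappa(\PP)}$ for a constant $c_\kappa$. Put $c_\kappa=0$ when \eqref{eExist} fails. Let $\omega$ be a non-trivial character of $\Gal(L/F)$, regarded as a Hecke character of $F$. Then $(2-\omega-\bar\omega)/3$ is the indicator of the inert primes. Primes of degree greater than one contribute $O(X^{1/2})$, so the sum in Theorem~\ref{tOne} equals
$$
\sum_\kappa c_\kappa\sum_{\N\PP\leq X}\frac{2-\omega(\PP)-\bar\omega(\PP)}3\,\psi(\N_{F/K}\PP)\,\overline{\spin_\kappa(\PP)}+O(X^{1/2}).
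$$
Theorem~\ref{tSpin} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tRam}]
The projectivization of $\bar\rho$ cuts out a totally real $A_4$-extension of $\Q$. It is the normal closure of the quartic field $K$ defined by $x^4-x^3-10x^2+3x+20$. Since $A_4$ has no subgroup of index $2$, condition \eqref{eA4} holds. The set $\mathcal C$ has positive density and is contained in $\mathcal C_K$. We use the following facts from \cite[Theorem 1.2 and \S4]{FU}, which build on \cite{R1,R2} and do not depend on Conjecture $C_{12}$.
\begin{itemize}
\item The field $K$ has class number $1$. For all but finitely many $p\in\mathcal C$, every unit of $\OO_K$ is a cube modulo $\pp$.
\item For $p\in\mathcal C$ outside a set of density zero, $p$ raises the level of $\rho$ if and only if a generator $\pi'$ of $\pp'$ is not a cube modulo $\pp$.
\end{itemize}

Take $\Sigma=\emptyset$. By the first fact, each of the two cubic characters $\chi$ of $(\OO_K/\pp)^\times$ extends to a unique $h\in\mathcal H_p$, and $h(\pp')=\chi(\pi')^{-1}$. So $\sum_{h\in\mathcal H_p}h(\pp')$ equals $2$ if $\pi'$ is a cube modulo $\pp$, and $-1$ otherwise.

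The field cut out by $\bar\rho$ is cyclic of degree $6$ over $K$. A prime $p\in\mathcal C_K$ lies in $\mathcal C$ precisely when the Frobenius of $\pp$ in this extension has order $3$. The indicator of this condition is a linear combination of Hecke characters $\psi(\pp)$. Let $C(X)$ count the $p\in\mathcal C$ up to $X$, and let $C'(X)$ count those for which $\pi'$ is not a cube modulo $\pp$. Theorem~\ref{tOne} gives
$$
2\big(C(X)-C'(X)\big)-C'(X)\ll X^{1-\eta},
$$
so $C'(X)=\frac23C(X)+O(X^{1-\eta})$. The second fact now yields the density $2/3$. The lifts attached to different primes ramify at different places, so there are infinitely many of them.
\end{proof}

\end{document}
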